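\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb{E}}
\newcommand{\mP}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\toas}{\xrightarrow{\rm a.s.}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spec}{spec}

\begin{document}

\title{Almost sure limits of the spectral radius of non-Hermitian random matrices under optimal moment conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The spectral radius of a large random matrix is a basic measure of stability, but the available almost sure limit theorems for it assume a finite fourth moment. We consider the corners of an infinite array whose mirror pairs $(a_{ij},a_{ji})$ are i.i.d., centered and of unit variance. We prove that the rescaled spectrum is almost surely asymptotically confined to the limiting ellipse if and only if $a_{11}$ and $a_{12}a_{21}$ have finite second moments. For i.i.d.\ entries, the spectral radius divided by $\sqrt n$ converges almost surely to a finite limit if and only if the entries have mean zero and finite variance. This settles two problems posed by Bordenave, Chafa\"i and Garc\'ia-Zelada. The method also allows the rows to be normalized by their sums. It gives the almost sure limit of the second eigenvalue of a random Markov matrix whose weights have bounded density, as conjectured by Bordenave, Caputo and Chafa\"i, with two moments in place of the conjectured four.
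\end{abstract}

\section{Introduction}

The outermost eigenvalues of a non-symmetric matrix decide whether a linear system is stable and how quickly a Markov chain forgets its starting point. Random models for such matrices are common in ecology \citep{May72,AT12} and in the study of neural networks \citep{SCS88}. In these applications the two interactions $a_{ij}$ and $a_{ji}$ between a pair of units are often dependent. A single outlying eigenvalue can change the conclusion, so the limiting empirical distribution of the eigenvalues is not enough.

For Hermitian matrices the matter has long been settled. \citet{BY88} showed that the rescaled norm of a centered Wigner matrix converges almost surely exactly when the diagonal entries have two moments and the off-diagonal entries have four.

For matrices with i.i.d.\ entries, the circular law holds almost surely under a second moment \citep{TV10}. Almost sure convergence of the spectral radius was proved by \citet{Gem86} under a growth condition on all moments, and by \citet{BY86} under a fourth moment. Convergence \emph{in probability} was later obtained by \citet{BCCT18} for symmetric laws with $2+\epsilon$ moments, and by \citet{BCG22} under a second moment alone, through a limit theorem for the characteristic polynomial. Section 1.1 of the latter paper lists almost sure convergence as an open problem. Its argument rests on tightness of the characteristic polynomial, which has no almost sure counterpart: already the first coefficient is unbounded in $n$, by the law of the iterated logarithm.

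For dependent mirror pairs the disc becomes an ellipse \citep{NO15}, and \citet{OR14} proved that there are almost surely no outliers under fourth moments. \citet[Section 1.1]{BCG22} predicted on heuristic grounds that the right condition is $\E|a_{12}a_{21}|^2<\infty$, and described this as work in progress. The characteristic polynomial in the Gaussian elliptic case was analyzed by \citet{FG23}. We know of no proof of the prediction.

A third question concerns random Markov matrices, obtained by dividing each row of a non-negative i.i.d.\ matrix by its sum. For weights of mean one and variance $\sigma^2$, with bounded density and finite fourth moment, \citet{BCC12} placed $\sqrt n|\lambda_2|$ asymptotically between $\sigma$ and $2\sigma$. On the basis of simulations they proposed that it converges almost surely to $\sigma$. Other non-Hermitian models with self-normalized entries have recently been studied by \citet{FHH26} and \citet{HL26}.

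Here we answer these three questions. Theorem \ref{thm:ell} gives necessary and sufficient conditions in the elliptic model, Theorem \ref{thm:iid} treats i.i.d.\ matrices with no prior moment assumption, and Theorem \ref{thm:markov} treats Markov matrices.

\medskip
\emph{Technical contributions:} One step of our proof resembles the analysis of sample correlation matrices by \citet{MJMY18}. They write the fluctuation of a random normalizer as a centered sum and merge it with the bilinear form that it multiplies, so that the total is a martingale. We apply a similar merging to the diagonal matrices with entries $n^{-1}\sum_j a_{ij}a_{ji}$, which for a real symmetric matrix are sample variances, and to the row sums of a Markov matrix. These diagonal matrices cannot be replaced by their limits through a norm bound, since they multiply a matrix whose entries can be as large as $n^{1/2-o(1)}$. After merging, we obtain an approximate inverse whose error is a series of matrix-valued martingales in $n$. For the converse we treat a large pair as a spike and, as in that paper, reduce to a Schur complement of fixed size.

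The approximate inverse is a sum over self-avoiding walks. Such sums were used by \citet{Mas14}, and their recursion is analogous to the Chebyshev recursion for non-backtracking walks \citep{FS10}. Our main estimate is a maximal inequality under second moments, Proposition \ref{prop:max}, which loses an arbitrarily small exponential factor in the length of the walk. Its proof draws on the flattening of a matrix chaos \citep{HP93}, on the role of separating vertices in graph matrices \citep{AMP16}, and on the averaging property behind the strong law for $U$-statistics \citep{Berk66}.

\medskip
\textbf{Model E.} Let $(a_{ij})_{i,j\ge1}$ be an infinite complex array. The pairs $(a_{ij},a_{ji})$, $i<j$, are i.i.d.\ copies of a pair $(x,y)$ with
\[
\E x=\E y=0,\qquad \E|x|^2=\E|y|^2=1,\qquad \tau=\E[xy].
\]
The laws of $x$ and $y$ may differ. The diagonal entries are i.i.d.\ copies of a variable $d$, independent of the pairs. We put $A_n=(a_{ij})_{i,j\le n}$. This nested coupling is the one for which the almost sure problem was posed.

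\medskip
\textbf{Notation.} We write $\varrho(\cdot)$ for the spectral radius and $\|\cdot\|$ for the operator or Euclidean norm. The Schatten $p$-norm is $\|\cdot\|_p$, so $\|\cdot\|_2$ is the Frobenius norm. The canonical vectors are $e_i$, the all-ones vector is $\one$, and $[n]=\{1,\dots,n\}$. Let $\mathcal F_n$ be the $\sigma$-field generated by $A_n$. Note that $|\tau|\le1$, and let
\[
\mathcal E_\tau=\{\bar u+\tau u:|u|\le1\}=\C\setminus\{z^{-1}+\tau z:0<|z|<1\}
\]
be the filled ellipse with semi-axes $1\pm|\tau|$.

\section{Main results}

Our first result, proved in Section \ref{sec:proofs}, determines when Model E has no outliers.

\begin{theorem}\label{thm:ell}
Assume Model E.

(i) If
\begin{equation}\label{eq:cond}
\E|d|^2<\infty\qquad\text{and}\qquad\E|xy|^2<\infty,
\end{equation}
then $\max\{\dist(\lambda,\mathcal E_\tau):\lambda\in\spec(A_n/\sqrt n)\}\toas0$.

(ii) If \eqref{eq:cond} fails, then $\limsup_n\varrho(A_n)/\sqrt n=\infty$ almost surely.
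\end{theorem}

When $y=\bar x$, the second condition in \eqref{eq:cond} is the fourth moment condition of \citet{BY88}. When $x$ and $y$ are independent, it holds automatically.

Part (i) is a one-sided inclusion. The reverse inclusion holds whenever the empirical eigenvalue distribution is known to fill the ellipse, and we do not claim it for arbitrary complex pairs.

\begin{corollary}\label{cor:real}
Assume Model E with real entries, $|\tau|<1$, and \eqref{eq:cond}. Then, almost surely, $\spec(A_n/\sqrt n)\to\mathcal E_\tau$ in Hausdorff distance and $\varrho(A_n)/\sqrt n\to1+|\tau|$.
\end{corollary}

The marginal laws and the correlation do not determine which alternative occurs. Let $g,g'$ be standard Gaussian, and let $\eta,\eta'$ be copies of a real variable with mean zero, variance one and infinite fourth moment, all independent. Take $d=0$ and let a fair coin choose between
\[
\text{(I)}\quad (x,y)=(g,g)\ \text{or}\ (\eta,\eta'),\qquad\qquad
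\text{(II)}\quad (x,y)=(\eta,\eta)\ \text{or}\ (g,g').
\]
The two models have the same marginals, and $\tau=1/2$ in both. Almost surely, $\varrho(A_n)/\sqrt n$ tends to $3/2$ in (I) and is unbounded in (II).

For independent entries the characterization needs no assumption on the law.

\begin{theorem}\label{thm:iid}
Let $(a_{ij})_{i,j\ge1}$ be i.i.d.\ copies of a complex random variable $a$, and let $A_n=(a_{ij})_{i,j\le n}$.

(i) If $\E a=0$ and $\E|a|^2=\sigma^2<\infty$, then $\varrho(A_n)/\sqrt n\toas\sigma$.

(ii) In every other case, $\limsup_n\varrho(A_n)/\sqrt n=\infty$ almost surely.
\end{theorem}

Consider next normalized rows. Let $(X_{ij})_{i,j\ge1}$ be i.i.d.\ and non-negative, with mean $m>0$ and variance $\sigma^2\in(0,\infty)$, and set
\[
M_n=\Big(\frac{X_{ij}}{X_{i1}+\dots+X_{in}}\Big)_{i,j\le n}.
\]
Since $\sum_n n\mP(X_{11}=0)^n<\infty$, this is almost surely well defined for large $n$. Order its eigenvalues, with multiplicity, so that $1=\lambda_1\ge|\lambda_2|\ge\dots\ge|\lambda_n|$.

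\begin{theorem}\label{thm:markov}
Almost surely, $\limsup_n\sqrt n\,|\lambda_2(M_n)|\le\sigma/m$. If $X_{11}$ also has a bounded density, then $\sqrt n\,|\lambda_2(M_n)|\toas\sigma/m$.
\end{theorem}

Compared with \citet[Theorem 1.2]{BCC12}, the upper bound is halved and the fourth moment is removed. The density is used only to quote their circular law for the lower bound.

\medskip
\emph{Outline for remainder of paper.} Section \ref{sec:prelim} introduces the self-avoiding sums and the approximate inverse. Section \ref{sec:sums} states their asymptotic properties. These are applied to Model E in Section \ref{sec:proofs} and to Markov matrices in Section \ref{sec:markov}. The maximal inequality on which they rest is proved in Section \ref{sec:found}.

\section{Preliminaries}\label{sec:prelim}

Subtracting a constant from the diagonal moves the spectrum of $A_n/\sqrt n$ by $O(n^{-1/2})$. We therefore take $\E d=0$ whenever $\E|d|^2<\infty$. For $i\ne j$ put $b_{ij}=a_{ij}a_{ji}-\tau$.

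\medskip
\textbf{Patterns.} For a tuple $\bi=(i_1,\dots,i_v)$ of \emph{distinct} indices, consider three kinds of monomial $m_\bi$:
\[
\begin{array}{lll}
\text{path:}&a_{i_1i_2}\cdots a_{i_{v-1}i_v},&v\ge2,\\[2pt]
\text{fold:}&a_{i_1i_2}\cdots a_{i_{v-2}i_{v-1}}\,b_{i_{v-1}i_v},&v\ge2,\\[2pt]
\ell\text{-lasso:}&a_{i_1i_2}\cdots a_{i_{v-1}i_v}\,a_{i_vi_\ell},&v\ge1,\ \ell\in[v]\setminus\{v-1\}.
\end{array}
\]
A \emph{pattern} $\Gamma$ of order $v=v(\Gamma)$ is a choice of one of these monomials and of a position $c\in[v]$. There are at most $v(v+1)$ patterns of order $v$. The associated $n\times n$ matrix is
\[
T_n^\Gamma=\sum_{\bi}m_\bi\,e_{i_1}e_{i_c}^T,
\]
where $\bi$ runs over the $v$-tuples of distinct elements of $[n]$. It vanishes if $v>n$.

Call an unordered pair $\{i,j\}$, with $i=j$ allowed, a \emph{site}. Variables at different sites are independent. The definitions give three facts.
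\begin{itemize}
\item[(P1)] The monomial $m_\bi$ has at least one and at most $v$ factors. They are centered and sit at distinct sites. Only the last can be of the form $b_{ij}$ or $a_{ii}$.
\item[(P2)] These sites form a connected graph with vertex set $\{i_1,\dots,i_v\}$.
\item[(P3)] For a given pattern, at most $2v$ tuples have the same set of sites. Indeed, the graph is a path, a cycle, or a cycle or loop with a tail.
\end{itemize}
Every term of $T_{n+1}^\Gamma$ that is absent from $T_n^\Gamma$ has a centered factor at a site containing $n+1$. Hence $T_n^\Gamma$, padded with zeros, is an $(\mathcal F_n)$-martingale.

Monomials with different sets of sites are orthogonal. By (P3) and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:L2}
\max\Big\{\E\|T_n^\Gamma\|_2^2,\ \E\|T_n^\Gamma\one\|^2,\ \E\|\one^TT_n^\Gamma\|^2,\ \E|\one^TT_n^\Gamma\one|^2\Big\}\le2\kappa_\Gamma\,v\,n^v,
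\end{equation}
where $\kappa_\Gamma$ is the second absolute moment of the last factor.

\medskip
\textbf{The approximate inverse.} Suppress $n$ from the notation. Let $W_v$ be the matrix of the path of order $v$ with $c=v$, and $B_v$ that of the fold with $c=v-1$. Let $L_v$ be the sum over $\ell$ of the matrices of the $\ell$-lassos of order $v$ with $c=\ell$. Set $W_1=I$ and $W_0=B_1=0$.

Multiplying $W_v$ by $A_n$ adds a step from $i_v$ to some index $j$. If $j$ is new we obtain $W_{v+1}$. If $j=i_\ell$ with $\ell\ne v-1$ we obtain $L_v$. If $j=i_{v-1}$, the last two factors have product $\tau+b_{i_{v-1}i_v}$, and $i_v$ has $n-v+1$ possible values. Thus
\[
W_vA_n=W_{v+1}+\tau(n-v+1)W_{v-1}+B_v+L_v,\qquad v\ge1.
\]
Multiplying by $w^v$ and summing gives the polynomial identity
\begin{equation}\label{eq:inv}
G(w)\big[(1+\tau nw^2)I-wA_n\big]=I-\Delta(w),
\end{equation}
where
\begin{equation}\label{eq:GD}
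G(w)=\sum_{v\ge1}w^{v-1}W_v,\qquad
\Delta(w)=\sum_{v\ge1}w^v\big(B_v+L_v-\tau vwW_v\big).
\end{equation}
The fluctuation of $\sum_ja_{ij}a_{ji}$ has become the last factor of the folds. The identity is algebraic, and holds for any constant $\tau$ and any $b_{ij}$ with $a_{ij}a_{ji}=\tau+b_{ij}$.

\section{Results on self-avoiding sums}\label{sec:sums}

In this section we assume Model E, \eqref{eq:cond} and $\E d=0$. By \eqref{eq:L2}, the Frobenius norm of $T_n^\Gamma$ is at most of order $n^{v/2}$. The next result, proved in Section \ref{sec:found}, implies that the operator norm is almost surely of smaller order, with enough uniformity to sum over patterns.

\begin{proposition}\label{prop:max}
For every $q>1$ there is a constant $C$, depending only on $q$ and the laws of $(x,y)$ and $d$, such that for all patterns $\Gamma$ of order $v$ and all $t>0$,
\[
\sum_{j\ge0}\mP\Big(\max_{n\le q^j}\|T_n^\Gamma\|>t\,q^{jv/2}\Big)\le\frac{Cq^v}{t^2}.
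\]
\end{proposition}

\begin{corollary}\label{cor:as}
For every $r\in(0,1)$, almost surely,
\begin{gather}
\mathcal N_n(r):=\sum_\Gamma r^vn^{-v/2}\|T_n^\Gamma\|\to0,\label{eq:N}\\
\sum_\Gamma r^vn^{-v/2}\big(\|T_n^\Gamma\one\|+\|\one^TT_n^\Gamma\|+|\one^TT_n^\Gamma\one|\big)=O(n^{1/8}).\label{eq:ones}
\end{gather}
\end{corollary}

\begin{proof}
Choose $q>1$ with $rq^{3/2}<1$, fix $\epsilon>0$, and apply Proposition \ref{prop:max} with $t=\epsilon q^v$. The sum of the probabilities over all pairs $(\Gamma,j)$ is at most $C\epsilon^{-2}\sum_vv(v+1)q^{-v}<\infty$. By the Borel--Cantelli lemma, only finitely many of the events occur. For large $n$, taking $j$ with $q^{j-1}<n\le q^j$, we get
\[
n^{-v/2}\|T_n^\Gamma\|\le\epsilon q^{3v/2}\qquad\text{for all }\Gamma.
\]
Hence $\limsup\mathcal N_n(r)\le\epsilon\sum_vv(v+1)(rq^{3/2})^v$, which proves \eqref{eq:N}.

Each of the three quantities in \eqref{eq:ones} is the norm of a martingale. By Doob's inequality and \eqref{eq:L2}, its maximum over $n\le q^j$ exceeds $q^{j/8}q^vq^{jv/2}$ with probability at most $Cvq^{-2v}q^{-j/4}$. This is summable over $(\Gamma,j)$, and we conclude in the same way.
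\end{proof}

\section{Proofs of the spectral radius results}\label{sec:proofs}

\subsection{Absence of outliers (Theorem \ref{thm:ell}-(i))}

Fix $r\in(0,1)$. By \eqref{eq:GD}, \eqref{eq:N} and the bound $vr^v\le C_r r^{v/2}$,
\[
\sup_{|w|\le r/\sqrt n}\|\Delta(w)\|\le\mathcal N_n(r)+n^{-1}+C_rn^{-1/2}\mathcal N_n(\sqrt r)\toas0.
\]
Put $w=z/\sqrt n$ in \eqref{eq:inv}. Almost surely, for large $n$, the matrix $(1+\tau z^2)I-zA_n/\sqrt n$ is invertible for all $|z|\le r$. So the spectrum of $A_n/\sqrt n$ lies in
\[
\C\setminus\{z^{-1}+\tau z:0<|z|<r\}.
\]
These sets are compact and decrease to $\mathcal E_\tau$ as $r\uparrow1$. \qed

\subsection{Necessity of the diagonal condition (Theorem \ref{thm:ell}-(ii))}\label{sec:diag}

This step uses no moment assumption on the off-diagonal entries. We need Landau's theorem in the following form: there is an absolute constant $C_0$ such that $|g'(0)|\le C_0$ whenever $g$ is holomorphic on the unit disc, $g(0)=1$, and $g$ omits the values $0$ and $-1$. It follows from Schottky's theorem and Cauchy's estimate; see \citet[Chapter XII]{Con78}.

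\begin{lemma}\label{lem:landau}
Let two $n\times n$ matrices $A,A'$ differ only in their last diagonal entries $d,d'$, and let $H$ be their common leading $(n-1)\times(n-1)$ block. If $\varrho(A),\varrho(A'),\varrho(H)\le R$, then $|d-d'|\le2C_0R$.
\end{lemma}

\begin{proof}
Assume $d\ne d'$. On $|w|<1/R$ the function
\[
f(w)=\frac{\det(I-wA)}{\det(I-wA')}=1+(d'-d)\,w\,\frac{\det(I-wH)}{\det(I-wA')}
\]
is holomorphic, has no zeros, and equals $1$ only at $w=0$. Its square root $g$ with $g(0)=1$ therefore omits $0$ and $-1$. Since $g'(0)=(d'-d)/2$, Landau's theorem gives the claim.
\end{proof}

Suppose $\E|d|^2=\infty$, and let $d'$ be an independent copy of $d$, so that $\E|d-d'|^2=\infty$. Fix $R>0$ and let
\[
O_n=\{\max(\varrho(A_{n-1}),\varrho(A_n))>R\sqrt n\}\in\mathcal F_n.
\]
Resample $a_{nn}$. If the old and new values differ by more than $2C_0R\sqrt n$, then by Lemma \ref{lem:landau} the event $O_n$ occurs for at least one of the two matrices. Hence
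\[
\mP(O_n\mid\mathcal F_{n-1})\ge\tfrac12\mP(|d-d'|>2C_0R\sqrt n).
\]
The right side is not summable. By L\'evy's conditional Borel--Cantelli lemma, $O_n$ occurs infinitely often almost surely. As $R$ is arbitrary, $\limsup\varrho(A_n)/\sqrt n=\infty$.

\subsection{Necessity of the mixed moment (Theorem \ref{thm:ell}-(ii))}

It remains to treat the case $\E d=0$, $\E|d|^2<\infty$ and $\E|xy|^2=\infty$. Fix $\epsilon\in(0,1)$. In this subsection $C$ denotes absolute constants.

\medskip
\textbf{Choice of scale.} For $n\ge n_0$ define $\vartheta_n$ by
\begin{equation}\label{eq:scale}
n^2\,\E\min(|xy|/\vartheta_n,1)^2=\epsilon.
\end{equation}
Then $\vartheta_n\uparrow\infty$, and $\vartheta_n^2/n^2=\epsilon^{-1}\E\min(|xy|,\vartheta_n)^2\uparrow\infty$.

We claim that $\sum_nn\mP(|xy|>\vartheta_n)=\infty$. Otherwise $\nu=\min\{k\ge n_0:\vartheta_k\ge|xy|\}$ has a finite second moment. Since $\vartheta_n/n$ increases, $n\min(|xy|/\vartheta_n,1)\le\nu$ for all $n\ge n_0$. The left side tends to zero pointwise, so dominated convergence contradicts \eqref{eq:scale}.

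For $j<n$, call $(j,n)$ \emph{large} if $|a_{jn}a_{nj}|>\vartheta_n$ and $|a_{jn}|,|a_{nj}|\le n$. The series $\sum_nn\mP(\max(|x|,|y|)>n)$ converges, so the expected number of large pairs is infinite. We will show that for all large $n$, uniformly over $j$ and over the values of a large pair,
\begin{equation}\label{eq:claim}
\mP\big(\varrho(A_n)\ge\tfrac14\sqrt{\vartheta_n}\ \big|\ a_{jn},a_{nj}\big)\ge1-C\epsilon.
\end{equation}

\medskip
\textbf{The resolvent of the minor.} Let $H$ be $A_n$ with rows and columns $j,n$ removed. It has the law of $A_{n-2}$. Put
\[
\tau'=\E[xy;|xy|\le\vartheta_n],\qquad
b'_{kl}=a_{kl}a_{lk}1_{\{|a_{kl}a_{lk}|\le\vartheta_n\}}-\tau'.
\]
By \eqref{eq:scale}, $\E|b'_{kl}|^2\le\epsilon\vartheta_n^2/n^2$. Also, with probability at least $1-\epsilon$, no product $a_{kl}a_{lk}$ with $k\ne l$ in $H$ exceeds $\vartheta_n$ in modulus. On that event \eqref{eq:inv} holds for $H$, with $G$ and $\Delta$ built from $\tau'$ and $b'$.

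Let $w_0=4\vartheta_n^{-1/2}$, so that $w_0\sqrt n\to0$. By \eqref{eq:L2}, the folds contribute at most
\[
\sum_{v\ge2}w_0^v\sqrt{2v}\,n^{v/2}\,\frac{\sqrt\epsilon\,\vartheta_n}{n}
=16\sqrt\epsilon\sum_{v\ge2}\sqrt{2v}\,(w_0\sqrt n)^{v-2}=32\sqrt\epsilon+o(1)
\]
to the $L^2$ norm of $\sup_{|w|\le w_0}\|\Delta(w)\|_2$. The other terms contribute $o(1)$. Likewise, $\sup_{|w|\le w_0}\|G(w)-I\|_2$ has $L^2$ norm $o(\sqrt n)$.

Write $\gamma(w)=1+\tau'(n-2)w^2$, which is $1+o(1)$ on $|w|\le w_0$. With probability at least $1-C\epsilon$, the inverse
\[
Q(w)=(\gamma(w)I-wH)^{-1}=(I-\Delta(w))^{-1}G(w)
\]
exists on $|w|\le w_0$ and satisfies $\|Q(w)\|_2\le4\sqrt n$ there. Condition on such an $H$.

\medskip
\textbf{The Schur complement.} Order the indices so that
\[
A_n=\begin{pmatrix}A_*&X\\Y&H\end{pmatrix},
\]
where $A_*$ is the $2\times2$ block on $\{j,n\}$. Then
\[
\det(\gamma I-wA_n)=\det(\gamma I-wH)\det(\gamma I_2-K(w)),\qquad K(w)=wA_*+w^2XQ(w)Y.
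\]
The pair $(X,Y)$ is independent of $H$ and $A_*$. An off-diagonal entry of $XQY$ has $L^2$ norm $\|Q\|_2\le4\sqrt n$. A diagonal entry has $L^1$ norm at most $\sum_k|Q_{kk}|+\sqrt2\|Q\|_2\le Cn$. By Cauchy's formula on $|w|=w_0$, twice these bounds hold for the expected suprema over $|w|\le w_0/2$.

On that smaller disc, the diagonal entries of $K$ are therefore $O_p(\vartheta_n^{-1/2}+n/\vartheta_n)$. The off-diagonal entries are $wa_{jn}$ and $wa_{nj}$, up to errors $O_p(\sqrt n/\vartheta_n)$. Since $|wa_{jn}|,|wa_{nj}|\le2n\vartheta_n^{-1/2}$ and $n/\vartheta_n\to0$, we obtain
\[
\det(\gamma I_2-K(w))=1-w^2a_{jn}a_{nj}+o_p(1)
\]
uniformly on $|w|\le w_0/2$.

Apply Rouch\'e's theorem on the circle $|w|=2|a_{jn}a_{nj}|^{-1/2}\le w_0/2$, where the main term has modulus at least $3$. With probability $1-o(1)$ the determinant has a zero $w_*$ inside this circle, and $w_*\ne0$. Then $\gamma(w_*)/w_*$ is an eigenvalue of $A_n$ of modulus at least $\frac14\sqrt{\vartheta_n}$. This proves \eqref{eq:claim}.

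\medskip
\textbf{Conclusion.} Let $Z_N$ count the large pairs $(j,n)$ with $n\le N$. It is a sum of independent indicators with $\E Z_N\to\infty$, so $Z_N/\E Z_N\to1$ in probability. Let $Z_N'$ count those among them for which $\varrho(A_n)<\frac14\sqrt{\vartheta_n}$. By \eqref{eq:claim}, $\E Z_N'\le C\epsilon\,\E Z_N+O(1)$. Markov's inequality gives
\[
\mP\big(Z_N-Z_N'\ge\tfrac14\E Z_N\big)\ge1-2C\epsilon-o(1).
\]
So with probability at least $1-2C\epsilon$ we have $\varrho(A_n)\ge\frac14\sqrt{\vartheta_n}$ infinitely often. Since $\vartheta_n/n\to\infty$ and $\epsilon$ is arbitrary, Theorem \ref{thm:ell}-(ii) follows. \qed

\subsection{Proofs of Corollary \ref{cor:real} and Theorem \ref{thm:iid}}

For Model E with real entries, $|\tau|<1$ and a centered diagonal of finite variance, the empirical eigenvalue distribution of $A_n/\sqrt n$ converges almost surely to the uniform law on $\mathcal E_\tau$ \citep{NO15}. Every disc centered in $\mathcal E_\tau$ thus eventually contains an eigenvalue. With Theorem \ref{thm:ell}-(i), this proves Corollary \ref{cor:real}.

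For Theorem \ref{thm:iid}-(i), the case $\sigma=0$ is trivial, so take $\sigma=1$. Model E holds with $\tau=0$ and $\E|xy|^2=1$, and Theorem \ref{thm:ell}-(i) gives the upper bound. The lower bound follows from the almost sure circular law for centered i.i.d.\ entries of unit variance \citep{TV10}.

For part (ii), the case $\E|a|^2=\infty$ is covered by Section \ref{sec:diag}. Otherwise $\mu=\E a\ne0$. The centered matrix $A_n-\mu\one\one^T$ is a multiple of $W_2+L_1$, so its norm is almost surely $o(n)$ by \eqref{eq:N}. The matrix $\mu\one\one^T/n$ is normal with spectrum $\{0,\mu\}$. Along the segment joining it to $A_n/n$, all eigenvalues therefore stay within $o(1)$ of $\{0,\mu\}$. By continuity, $A_n/n$ has an eigenvalue tending to $\mu$. \qed

\section{Proof of the Markov matrix result}\label{sec:markov}

By scaling take $m=1$, and write $X_{ij}=1+\sigma a_{ij}$. The $a_{ij}$ satisfy Model E and \eqref{eq:cond}, with $\tau=0$. Then
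\[
M_n=n^{-1}D^{-1}(\one\one^T+\sigma A_n),\qquad D=I+\sigma S,\qquad S=\diag\Big(n^{-1}\sum_{j\le n}a_{ij}\Big).
\]
Fix $r\in(0,1)$. The estimates below hold almost surely and uniformly on $|w|\le r/\sqrt n$.

\medskip
\textbf{Absorbing the normalization.} Put $P(w)=D-wA_n$. By \eqref{eq:inv},
\[
G(w)P(w)=I-\widetilde\Delta(w),\qquad\widetilde\Delta=\Delta-\sigma GS.
\]
Multiplying $W_v$ on the right by $nS$ adds a factor $a_{i_vj}$ and leaves the column index at $i_v$. Split the sum according to whether $j$ is new, equals $i_{v-1}$, or is another index of the tuple. This shows that $nW_vS$ is the sum of the path of order $v+1$, the fold of order $v$ (if $v\ge2$), and the lassos of order $v$, all with $c=v$. Consequently
\[
\widetilde\Delta(w)=\sum_\Gamma f_\Gamma(w)T_n^\Gamma,\qquad|f_\Gamma(w)|\le C_{r,\sigma}\,r^vn^{-v/2}.
\]
By \eqref{eq:N}, $\|\widetilde\Delta\|\to0$. Hence $P(w)$ is invertible for large $n$, with $P^{-1}=(I-\widetilde\Delta)^{-1}G$.

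\medskip
\textbf{Removing the Perron eigenvalue.} By \eqref{eq:ones},
\[
\one^TG\one=n+O(n^{5/8}),\qquad\|G\one\|=O(n^{5/8}),\qquad\|\one^T\widetilde\Delta\|=O(n^{1/8}).
\]
Therefore
\[
h(w):=n^{-1}\one^TP^{-1}\one=n^{-1}\one^TG\one+n^{-1}\one^T\widetilde\Delta(I-\widetilde\Delta)^{-1}G\one=1+O(n^{-1/4}).
\]
The rank-one determinant formula gives
\[
\det D\,\det\Big(I-\frac{nw}{\sigma}M_n\Big)=\det\Big(P(w)-\frac w\sigma\one\one^T\Big)=\det P(w)\,\Big(1-\frac{nw}{\sigma}h(w)\Big).
\]
For large $n$, the function $nwh(w)/\sigma$ has exactly one zero in the disc and has modulus greater than one on its boundary. By Rouch\'e's theorem, the right side has exactly one zero in the disc. So $M_n$ has exactly one eigenvalue of modulus at least $\sigma/(r\sqrt n)$, counted with multiplicity. Letting $r\uparrow1$ proves the upper bound.

If $X_{11}$ has a bounded density, the empirical eigenvalue distribution of $\sqrt nM_n$ converges almost surely to the uniform law on $\{|z|\le\sigma\}$ \citep[Theorem 1.3]{BCC12}. This gives the lower bound. \qed

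\section{Proofs of asymptotic properties of self-avoiding sums}\label{sec:found}

\subsection{A moment bound for weighted patterns}

The variables at a site are $a_{ij},a_{ji},b_{ij}$, or $a_{ii}$ alone. Call these symbols \emph{letters}. In this subsection we substitute other random variables $\xi$ for the letters, and write $\xi_\bi$ for the resulting monomial.

\begin{lemma}\label{lem:schatten}
Suppose that the variables $\xi$ are independent across sites and centered, with $\E|\xi|^2\le1$ and $|\xi|\le\beta$ for some $\beta\ge1$. For a pattern of order $v$ and deterministic coefficients $\alpha_\bi\in\C$, put
\[
T(\alpha)=\sum_\bi\alpha_\bi\xi_\bi\,e_{i_1}e_{i_c}^T,\qquad V_u=\sum_{\bi\ni u}|\alpha_\bi|^2\quad(u\in[n]).
\]
Then, for $2<p<4$ and $\theta=2-4/p$,
\[
\big(\E\|T(\alpha)\|^p\big)^{1/p}\le2v\,(9\beta)^{\theta v}\Big(\sum_uV_u^{p/2}\Big)^{1/p}.
\]
\end{lemma}

\begin{proof}
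We bound the Schatten norms of orders $2$ and $4$, and interpolate. As in \eqref{eq:L2},
\begin{equation}\label{eq:end2}
\big(\E\|T(\alpha)\|_2^2\big)^{1/2}\le\sqrt{2v}\Big(\sum_\bi|\alpha_\bi|^2\Big)^{1/2}.
\end{equation}

\emph{Reduction to uniform phases.} A site carries at most three variables $\xi^l$. Given all the $\xi$, and independently for each site, draw unit complex numbers $(\omega^l)$ with density
\[
1+(3\beta)^{-1}\sum_l\operatorname{Re}(\overline{\xi^l}\,\omega^l)
\]
relative to Haar measure on the torus. The $\xi^l$ are centered, so unconditionally all the phases are independent and uniform. Moreover $\E[\omega^l\mid\xi]=\xi^l/(6\beta)$.

Let $T^\omega$ be $T(\alpha)$ with $\omega$ in place of $\xi$. By (P1), $T(\alpha)=(6\beta)^k\E[T^\omega\mid\xi]$, where $k\le v$ is the number of factors. Jensen's inequality gives
\begin{equation}\label{eq:phase}
\E\|T(\alpha)\|_4^4\le(6\beta)^{4v}\,\E\|T^\omega\|_4^4.
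\end{equation}

\emph{Flattening.} Write $T^\omega=\sum_\Lambda\omega_\Lambda C_\Lambda$, where $\Lambda$ runs over sets of letters and $\omega_\Lambda$ is the product of their phases. Define a block matrix $F$, indexed by sets of letters, by $F_{\mathsf S,\mathsf P}=C_{\mathsf S\cup\mathsf P}$ if $\mathsf S\cap\mathsf P=\emptyset$, and $F_{\mathsf S,\mathsf P}=0$ otherwise.

We have $\bar\omega_\Lambda\omega_{\Lambda'}=\bar\omega_{\mathsf P}\omega_{\mathsf P'}$ with $\mathsf P=\Lambda\setminus\Lambda'$ and $\mathsf P'=\Lambda'\setminus\Lambda$. These variables are orthonormal as $(\mathsf P,\mathsf P')$ ranges over disjoint pairs. Hence
\begin{equation}\label{eq:flat}
\E\|T^\omega\|_4^4=\E\|(T^\omega)^*T^\omega\|_2^2
=\sum_{\mathsf P\cap\mathsf P'=\emptyset}\Big\|\sum_{\mathsf S}F_{\mathsf S,\mathsf P}^*F_{\mathsf S,\mathsf P'}\Big\|_2^2\le\|F\|_4^4.
\end{equation}

\emph{A shared vertex.} The letters of $m_\bi$ and the index $i_1$ determine $\bi$, since the walk can be followed from $i_1$. So every non-zero scalar entry of $F$ equals a single coefficient $\alpha_\bi$. It lies in row $(\mathsf S,i_1)$ and column $(\mathsf P,i_c)$, where $\mathsf S$ and $\mathsf P$ partition the letters of $m_\bi$. Each tuple produces at most $2^v$ entries. Delete the zero rows and columns of $F$.

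Say that a row or column $(\mathsf S,i)$ \emph{contains} $u$ if $u=i$ or $u$ belongs to the site of a letter of $\mathsf S$. Each row and column contains at most $v$ vertices. Let $\Pi_u$ and $\Pi_u'$ be the coordinate projections onto the rows and columns that contain $u$. Then $\sum_u\Pi_u\le vI$ and $\sum_u\Pi_u'\le vI$.

For a non-zero entry, the vertex sets of its row and column are non-empty, and every site of $m_\bi$ lies within one of them. By (P2) they share a vertex $u$. Assign the entry to one such $u$. This gives
\[
F=\sum_u\Pi_uF_u\Pi_u'=[\Pi_1\cdots\Pi_n]\,\diag(F_u)\,[\Pi_1'\cdots\Pi_n']^T,\qquad\|F_u\|_2^2\le2^vV_u.
\]
The outer factors have norm at most $\sqrt v$, so $\|F\|_4\le v(\sum_u\|F_u\|_2^4)^{1/4}$. With \eqref{eq:phase}, \eqref{eq:flat} and $6\sqrt2<9$, we obtain
\begin{equation}\label{eq:end4}
\big(\E\|T(\alpha)\|_4^4\big)^{1/4}\le v(9\beta)^v\Big(\sum_uV_u^2\Big)^{1/4}.
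\end{equation}

\emph{Interpolation.} Discard the tuples with $\alpha_\bi=0$. Put $\bar V_\bi=\max_{u\in\bi}V_u>0$ and $\Sigma=\sum_uV_u^{p/2}$. For $0\le\operatorname{Re}\zeta\le1$ define
\[
\alpha_\bi(\zeta)=\alpha_\bi\,\bar V_\bi^{\,p(2-\zeta)/8-1/2},
\]
so that $\alpha(\theta)=\alpha$. On $\operatorname{Re}\zeta=0$,
\[
\sum_\bi|\alpha_\bi(\zeta)|^2=\sum_\bi|\alpha_\bi|^2\bar V_\bi^{p/2-1}\le\sum_\bi|\alpha_\bi|^2\sum_{u\in\bi}V_u^{p/2-1}=\Sigma.
\]
On $\operatorname{Re}\zeta=1$, since $p/4-1<0$,
\[
\sum_{\bi\ni u}|\alpha_\bi(\zeta)|^2=\sum_{\bi\ni u}|\alpha_\bi|^2\bar V_\bi^{p/4-1}\le V_u^{p/4}.
\]
The norms $(\E\|\cdot\|_p^p)^{1/p}$ are non-commutative $L^p$ norms, and form a complex interpolation scale with constant one \citep[Section 2]{PX03}. The map $\zeta\mapsto T(\alpha(\zeta))$ is bounded and analytic on the strip, and $1/p=(1-\theta)/2+\theta/4$. By \eqref{eq:end2} and \eqref{eq:end4},
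\[
\big(\E\|T(\alpha)\|_p^p\big)^{1/p}\le\big(\sqrt{2v}\,\Sigma^{1/2}\big)^{1-\theta}\big(v(9\beta)^v\Sigma^{1/4}\big)^\theta\le2v(9\beta)^{\theta v}\Sigma^{1/p}.
\]
Since $\|\cdot\|\le\|\cdot\|_p$, the lemma follows.
\end{proof}

\subsection{Summation over scales}

The next lemma is what allows us to assume exactly two moments. For $p>2$ let $\chi(s)=\min(s^{p/2},s^{1/2})$.

\begin{lemma}\label{lem:scales}
Let $(U_j)_{j\ge j_0}$ be non-negative random variables with $\E U_j\le\mu$. Suppose that $\E\min(U_{j+1},s)\ge\E\min(U_j,s)$ for all $j$ and all $s>0$. Then, for $q>1$ and $p>2$,
\[
\sum_{j\ge j_0}q^j\,\E\chi(q^{-j}U_j)\le C_{p,q}\,\mu.
\]
\end{lemma}

\begin{proof}
Fix $s>0$ and put $J_j=\E\min(U_j,sq^{j-1})\in[0,\mu]$. Then
\[
J_{j+1}\ge\E\min(U_j,sq^j)\ge J_j+s(1-q^{-1})\,q^j\,\mP(U_j\ge sq^j).
\]
Telescoping gives
\[
\sum_jq^j\,\mP(q^{-j}U_j\ge s)\le\frac{q}{q-1}\cdot\frac\mu s.
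\]
Integrate against $\chi'(s)\,ds$, and note that $\int_0^\infty s^{-1}\chi'(s)\,ds=1+p/(p-2)$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:max}}

\textbf{Partial symmetrization.} Full symmetrization would double every variance and cost a factor $2^v$, so we symmetrize only the tails.

Let $\kappa=\max(1,\E|b_{12}|^2,\E|d|^2)$. For a site $e$, let $Z_e$ be $(a_{ij},a_{ji},b_{ij}/\sqrt\kappa)$ if $e=\{i,j\}$ with $i<j$, and $a_{ii}/\sqrt\kappa$ if $e=\{i\}$. Its components are centered with variance at most one. Let $(Z_e')$ be an independent copy of the family. For a large $R\ge1$, put $\mathcal B_e=\{\max(\|Z_e\|,\|Z_e'\|)>R\}$ and
\[
(\widetilde Z_e,s_e)=
\begin{cases}
\big(Z_e-\E[Z_e\mid\|Z_e\|\le R],\ \mP(\|Z_e\|\le R)^{-1/2}\big)&\text{off }\mathcal B_e,\\[2pt]
\big(Z_e-Z_e',\ \|Z_e-Z_e'\|\big)&\text{on }\mathcal B_e.
\end{cases}
\]
Integrating over $Z_e'$, separately for $\|Z_e\|\le R$ and $\|Z_e\|>R$, gives $\E[\widetilde Z_e\mid Z_e]=Z_e$. Also
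\[
\E s_e^2=\mP(\|Z_e\|\le R)+\E[\|Z_e-Z_e'\|^2;\mathcal B_e].
\]
Fix $R$ so large that this is at most $q^{1/3}$ for both types of site. Put $\beta=2R$. Then fix $p\in(2,4)$ so close to $2$ that $(9\beta)^{2\theta}\le q^{1/3}$.

Write $\widetilde Z_e=s_e\xi_e$, with $\xi_e=0$ if $s_e=0$. Let $\mathcal M$ be generated by all the $s_e$ and the events $\mathcal B_e$. Given $\mathcal M$, the $\xi_e$ are independent. Off $\mathcal B_e$, their components are centered, have variance at most one, and are bounded by $2R$. On $\mathcal B_e$, they are bounded by one and symmetric, as one sees by exchanging $Z_e$ and $Z_e'$. So Lemma \ref{lem:schatten} applies conditionally on $\mathcal M$.

\medskip
\textbf{One scale.} Let $N=\lfloor q^j\rfloor$. We may assume $N\ge v$, since otherwise the matrices vanish. Let $\widetilde T_N$ be the pattern matrix built from $\widetilde Z$. It equals $T(\alpha)$, where $\alpha_\bi$ is the product of $s_e$ over the sites of $m_\bi$. By (P1), $T_N^\Gamma$ equals $\E[\widetilde T_N\mid Z]$ multiplied by $1$ or $\sqrt\kappa$.

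Let $\Phi(s)=s^p$ for $0\le s\le1$ and $\Phi(s)=1+p(s-1)$ for $s>1$. This function is convex and increasing, with $\Phi(1)=1$. Doob's inequality, followed by Jensen's inequality, gives
\[
\pi_j:=\mP\Big(\max_{n\le N}\|T_n^\Gamma\|>tq^{jv/2}\Big)
\le\E\Phi\Big(\frac{\|T_N^\Gamma\|}{tq^{jv/2}}\Big)
\le\E\Phi\Big(\frac{\sqrt\kappa\,\|\widetilde T_N\|}{tq^{jv/2}}\Big).
\]
Now $\Phi(s)\le p\Psi(s^p)$, where $\Psi(s)=\min(s,s^{1/p})$ is concave, increasing and subadditive, and $\Psi(s^{p/2})=\chi(s)$. Put $\Theta=4\kappa v^2q^{v/3}t^{-2}$. Conditional Jensen's inequality and Lemma \ref{lem:schatten} yield
\begin{equation}\label{eq:onescale}
\pi_j\le p\,\E\Psi\Big(\sum_{u\le N}(\Theta q^{-jv}V_u)^{p/2}\Big)\le pN\,\E\chi(\Theta q^{-jv}V_1).
\end{equation}
The last step also uses that the law of the array $(s_e)$ is invariant under permutations of the indices. This is true even when $x$ and $y$ have different laws, because $s_e$ is attached to an unordered pair.

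\medskip
\textbf{All scales.} Let $U_j$ be the average of $\alpha_\bi^2$ over the tuples in $[N]$ that contain the index $1$. There are at most $vN^{v-1}$ of them, so
\[
q^{-jv}V_1\le vq^{-j}U_j,\qquad\E U_j\le q^{v/3}.
\]
The variable $U_{j+1}$ is the average of the images of $U_j$ under the permutations of $[\lfloor q^{j+1}\rfloor]$ that fix $1$. Each image has the law of $U_j$. By concavity, $\E\min(U_{j+1},s)\ge\E\min(U_j,s)$ for every $s>0$.

Lemma \ref{lem:scales} therefore applies to the variables $\Theta vU_j$. With \eqref{eq:onescale} it gives
\[
\sum_j\pi_j\le p\sum_jq^j\,\E\chi(q^{-j}\Theta vU_j)\le4p\kappa C_{p,q}\,\frac{v^3q^{2v/3}}{t^2}\le\frac{Cq^v}{t^2}.
\]
The choices of $R$ and $p$ did not depend on $\Gamma$ or $t$, so neither does $C$. \qed

\end{document}
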